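\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\tK}{\widetilde K}
\newcommand{\perf}{{\mathrm{perf}}}
\newcommand{\sep}{{\mathrm{sep}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Olog}{\Omega^{\log}}

\title{Finite covers, pencils, and regular functions in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

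\begin{abstract}
For normal varieties of any dimension over algebraically closed fields of characteristic $p>0$, this paper shows that the \'etale fundamental group determines the perfection of the ring of regular functions, provided that some regular function is nonconstant. In particular, normal affine varieties of positive dimension are anabelian in the absence of any Galois action: every isomorphism between their fundamental groups comes from an isomorphism between their perfections, which is unique up to a power of Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

An affine variety in characteristic $p$ has a great many finite \'etale covers. Every regular function $f$ defines one by the equation $y^p-y=f$, and these covers move in families of unbounded dimension. The fundamental group is therefore very large, and it depends on the ground field even when that field is algebraically closed. One may hope that it remembers the variety. Nothing of the kind holds in characteristic zero, where all affine spaces are simply connected.

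The \emph{perfection} $R^\perf$ of a domain $R$ of characteristic $p$ is obtained by adjoining all $p$--power roots of its elements. Passing to the perfection does not change the fundamental group, so the strongest reasonable question is the following.

\begin{question}\label{Q}
Is a normal affine variety of positive dimension over an algebraically closed field of characteristic $p$ determined, up to perfection, by its \'etale fundamental group?
\end{question}

For curves, the question goes back to D.~Harbater and A.~Tamagawa \cite{Har95,Tam99,Tam02}; see \cite{HOPS} for background. The set of finite quotients is not enough, since for a curve of genus $g$ with $n>0$ cusps it depends only on $p$ and $2g+n$ \cite{Ray94,Har94}. Tamagawa recovered $g$, $n$, and the inertia groups from the profinite group, and settled the case of genus zero over $\overline\F_p$ \cite{Tam99}. A.~Sarashina settled the case of once-punctured elliptic curves over $\overline\F_p$ for odd $p$ \cite{Sar}. Hyperbolic curves over $\overline\F_p$ are determined up to finitely many possibilities, by work of M.~Raynaud, F.~Pop, M.~Sa\"idi, and Tamagawa \cite{Ray02,PS,Tam04}; see also \cite{Yang}. In higher dimensions, P.~Achinger proved that connected affine schemes in characteristic $p$ are $K(\pi,1)$ spaces, and that affine spaces of different dimensions have different fundamental groups \cite{Ach}.

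The aim of this paper is to answer Question \ref{Q} in every dimension.

\begin{theorem}\label{main_affine_EZ}
If two normal affine varieties of positive dimension over algebraically closed fields of characteristic $p$ have isomorphic fundamental groups, then their ground fields are isomorphic, and so are their perfections. Every isomorphism of the fundamental groups is induced by an isomorphism of the perfections.
\end{theorem}

The precise form is Theorem \ref{main_affine}. It gives, for example,
$$\mathrm{Out}\big(\pi_1(\mathbb A^n_k)\big)\cong\mathrm{Aut}\big(k[x_1,\dots,x_n]^\perf\big)/\mathrm{Frob}^\Z\qquad(n\ge1),$$
where $\mathrm{Aut}$ means ring automorphisms. Perfection cannot be avoided, since the normal surface $z^p=xy$ has the fundamental group of the plane. Normality cannot simply be dropped, since gluing two points of a curve adds a free factor $\widehat\Z$ whichever points are chosen. Without affineness, the regular functions still survive.

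\begin{theorem}\label{main_ring_EZ}
Among normal varieties over algebraically closed fields of characteristic $p$ that carry a nonconstant regular function, the fundamental group of $U$ determines the ring $\cO(U)^\perf$.
\end{theorem}

The precise form is Theorem \ref{main_ring}. Our results say nothing about proper varieties or about tame fundamental groups, because wild ramification is used throughout.

\subsection*{Ingredients}
The use of jump loci in the proof adapts an idea from Y.~Liu's work on profinite isomorphisms between hyperbolic $3$--manifold groups \cite{Liu}, although no result of that paper is used. There, an isomorphism matches the periodic trajectories of two flows up to a profinite exponent $\mu$. The isomorphism must preserve the zeros of the Alexander polynomials of all finite covers, and a suitable cover has zeros rigid enough to force $\mu^2=1$. Trace identities then carry the comparison from the trajectories to the whole group.

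For us, the role of the trajectories is played by \emph{pencils}, that is, maps from finite covers to affine curves. An isomorphism $\Psi$ of fundamental groups turns a pencil into a system of subspaces of $\ell$--adic $H^1$ with vanishing cup products. Over $\mathbb C$, Hodge theory would produce a pencil from these, as in the Castelnuovo--de Franchis theorem and its extensions \cite{Ara,Cat}. In characteristic $p$, vanishing of cup products does not suffice: they all vanish on a small open subset of a supersingular abelian surface. We observe that our subspaces are cut out by rational idempotents of deck groups, so they come from semiabelian varieties. The whole tower of covers then shows that these have a toric part, and residues finish the argument.

On each pencil we need the one-dimensional case of the theorem, in functorial form and over any algebraically closed field. We prove it in full. First we recover the local fields at the cusps. For finite residue fields, such a local theorem is due to S.~Mochizuki and V.~Abrashkin \cite{Moc,Abr}. The map induced by $\Psi$ on global Artin--Schreier characters may still fail to be algebraic, and we measure the failure by a quantity $\delta$, the counterpart of $\mu$. In place of the zeros of Alexander polynomials we use the loci where $p$--ranks of further covers drop, and we find enough of them to force $\delta=0$. The use of theta divisors to control such loci is due to Raynaud and Tamagawa \cite{Ray82,Tam03}. The principle that a group isomorphism preserving a subvariety should be algebraic also appears in \cite{Zil}.

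Finally, the isomorphisms of the individual pencils are glued by an identity for $(f+g)^{p+1}$. Rebuilding a field from its one-dimensional subfields is a theme of birational anabelian geometry; compare \cite{BT}.

\subsection*{Organization}
Section \ref{Sec-I} reviews Artin--Schreier theory and cusps. Section \ref{Sec-II} reviews theta divisors, twisted curves, and Albanese varieties. Section \ref{Sec-local} treats local fields. Section \ref{Sec-delta} proves $\delta=0$, and Section \ref{Sec-curves} deduces the case of curves. Section \ref{Sec-pencils}, which is independent of Sections \ref{Sec-local}--\ref{Sec-curves}, establishes the correspondence of pencils. Section \ref{Sec-main} states and proves the main theorems.

\section{Preliminary I}\label{Sec-I}
In this section, we fix notation and recall facts about covers of degree $p$.

\subsection{Covers}
Varieties are integral and separated, over algebraically closed fields of characteristic $p$. A \emph{cover} is a connected finite \'etale cover. For a normal variety $U$, let $\tK$ be the union of the function fields of its covers $V$ in a separable closure, and let $\tO=\bigcup_V\cO(V)$. Then $\Pi=\pi_1(U)=\Gal(\tK/k(U))$, and $V$ corresponds to an open subgroup $\Pi_V$. The letter $\ell$ denotes a prime other than $p$. A dominant morphism of normal varieties has open image on $\pi_1$, so it is injective on $H^1(-,\Q_\ell)$.

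\begin{convention}
We consider an isomorphism of profinite groups $\Psi\colon\Pi_A\to\Pi_B$, and mark corresponding objects by the subscripts $A$ and $B$. Induced maps on cohomology, from $A$ to $B$, are denoted by $\psi$. A map $\varphi$ is \emph{equivariant} if $\varphi(\gamma x)=\Psi(\gamma)\varphi(x)$.
\end{convention}

\subsection{Artin--Schreier classes}
Put $\wp(x)=x^p-x$, and write $[f]\in H^1(-,\F_p)$ for the class of the equation $\wp(y)=f$. Since $[f^p]=[f]$, this makes sense on perfections. For $L=k((u))$, every class in $H(L)=L/\wp L$ has a unique \emph{reduced representative} $\sum c_mu^{-m}$, summed over $m>0$ prime to $p$. Its pole order is the \emph{conductor} of the class.

\begin{lemma}\label{indep}
Let $\sigma_1,\dots,\sigma_r\colon k'\to k$ be field isomorphisms, no two of which differ by an integer power of Frobenius. Let $x_j\in k((u))^\perf$. If $[\sum_j\sigma_j(a)x_j]=0$ for all $a\in k'$, then no $x_j$ has a pole. For $r=1$, infinitely many $a$ suffice. If instead $x_j\in\cO(V)^\perf$ for a variety $V$, then the same hypothesis forces all $x_j$ to be constant.
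\end{lemma}

\begin{proof}
Write $x_j=\sum c_{j,\nu}u^{-\nu}$. The coefficient of $u^{-m}$ in the reduced representative is the finite sum $\sum_{j,i}(\sigma_j(a)c_{j,mp^i})^{p^{-i}}$. Apply linear independence of characters, or count roots if $r=1$. For the last assertion, restrict to a curve on which a given $x_j$ is nonconstant, and expand at a pole.
\end{proof}

\subsection{Curves and cusps}
Let $Y$ be a smooth projective curve of genus $g$, and let $K_y$ be its complete local field at a point $y$. As Frobenius minus $1$ is surjective on $H^1(Y,\cO)$, every $r\in K_y$ is congruent to some $f-\wp(h)$ modulo regular elements, where $f\in\cO(Y-y)$ and $h\in K_y$ have pole orders bounded in terms of that of $r$. This gives an exact sequence
\begin{equation}\label{ASseq}
0\to H^1(Y,\F_p)\to H^1(Y-y,\F_p)\to H(K_y)\to0.
\end{equation}
A class of conductor $m>0$ defines a curve of genus $g'$, where
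\begin{equation}\label{RH}
2g'-2=p(2g-2)+(p-1)(m+1).
\end{equation}

The Cartier operator $C$ satisfies $C(h^p\eta)=hC\eta$ and $\Res\eta=(\Res C\eta)^p$. A form $\omega$ with $C\omega=\omega$ has at most simple poles, and satisfies
\begin{equation}\label{reswp}
\Res(\wp(h)\omega)=\wp(\Res h\omega).
\end{equation}
Let $\Olog(Y)$ be the finite group of regular forms fixed by $C$. Serre duality restricts to a perfect pairing $H^1(Y,\F_p)\times\Olog(Y)\to\F_p$ \cite{Ser58}. It is given by $\langle[f],\omega\rangle=\Res_y(h\omega)$, where $f\in\cO(Y-y)$ equals $\wp(h)$ in $K_y$.

Now let $U$ be a smooth affine curve. We often name a cover by its smooth compactification $Y$. The added points are its \emph{cusps}. A \emph{pro-cusp} is a place of $\tK$ over a cusp of $U$. By \eqref{ASseq}, the pro-cusps are exactly the ramified places, and distinct pro-cusps have distinct inertia groups. All sufficiently large covers have genus at least $5$ and several cusps over each cusp of $U$: use \eqref{RH}, and then an \'etale cover of the compactification.

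\begin{theorem}[{Tamagawa \cite[Sections 1 and 2]{Tam99}}]\label{Tam}
An isomorphism $\Psi$ between the fundamental groups of two smooth affine curves over algebraically closed fields of characteristic $p$ matches the inertia groups of their pro-cusps bijectively. Corresponding covers have the same genus.
\end{theorem}

Hence $\Psi$ induces isomorphisms $\pi_1(Y_A)\cong\pi_1(Y_B)$. We define $\psi\colon\Olog(Y_A)\to\Olog(Y_B)$ by $\langle\psi n,\psi\omega\rangle=\langle n,\omega\rangle$. It commutes with deck transformations, and with pullback, which is dual to corestriction.

\begin{lemma}\label{conductors}
The inertia group of a pro-cusp is the full absolute Galois group of the local field. Moreover, $\Psi$ preserves the conductors of the $\F_p$--valued characters of its open subgroups.
\end{lemma}

\begin{proof}
The local Galois group is prosolvable. So it suffices to realize every cyclic extension of prime degree of $K_y$ globally, for the cusps $y$ of all large covers. In degree $p$ this is \eqref{ASseq}. In degree $\ell$ it holds because there are at least two cusps. For the second assertion, extend a local character by \eqref{ASseq}, and read its conductor from \eqref{RH}.
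\end{proof}

\section{Preliminary II}\label{Sec-II}
In this section, we collect the geometry needed in Sections \ref{Sec-delta} and \ref{Sec-pencils}.

\subsection{Theta divisors}
Call a line bundle $M$ on a proper curve \emph{good} if Frobenius $H^*(M)\to H^*(M^p)$ is bijective. Call a torsion bundle of order prime to $p$ \emph{ordinary} if all the $M^{p^i}$ are good. On a smooth curve $Y$ of genus $g$, such torsion bundles correspond to finite order characters $\rho\colon\pi_1(Y)\to k^\times$. A nontrivial one is ordinary if and only if $\dim_kH^1(\pi_1(Y),\rho)=g-1$. Indeed, on the associated cyclic cover, $H^1(\F_p)\otimes k$ is the largest subspace of $H^1(\cO)$ on which Frobenius is bijective.

\begin{theorem}[{Raynaud \cite[Th\'eor\`eme 4.1.1]{Ray82}, Tamagawa \cite[Theorem 2.5]{Tam03}}]\label{theta}
Let $Y$ be a smooth projective curve, let $s\in\{0,1\}$, and let $D$ be an effective divisor of degree $s(p-1)$. Then Frobenius $H^*(M)\to H^*(M^p(D))$ is bijective for all $M$ in a dense open subset of $\Pic^{-s}(Y)$.
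\end{theorem}

The next estimate is the usual companion of this theorem in the same works.

\begin{lemma}\label{count}
Let $\Theta$ be a proper closed subset of an abelian variety $J$ of dimension $g\ge1$. There is a constant $c$ such that every coset of $J[m]$, for $p\nmid m$, meets $\Theta$ in at most $cm^{2g-2}$ points. Hence some point $\xi$ of finite order prime to $p$ satisfies $p^i\xi\notin\Theta$ for all $i$.
\end{lemma}

\begin{proof}
Enlarge $\Theta$ to a divisor, and fix a very ample $H$. Given $x\in J$, cut out a curve $\Gamma\ni x$ by $g-1$ members of $|H|$, with no component in $[m]\Theta$. Then $[m]^{-1}\Gamma$ contains $[m]^{-1}(x)$, and meets $\Theta$ properly with intersection number $m^{2g-2}(H^{g-1}\cdot\Theta)$. For $m=p^e-1$, at most $ecm^{2g-2}$ points of $J[m]$ violate the last assertion, so a large $e$ works.
\end{proof}

\subsection{Twisted curves}\label{twisted}
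Let $\mathcal Y$ be a projective nodal curve of genus $g$ over a complete local ring with residue field $k$. Suppose every node has a local equation $uv=b^\ell$. Then $\mathcal Y$ underlies a twisted curve with stabilizer $\mu_\ell$ at every node \cite{Ols}.

On a normalized component of a geometric fiber, an $\ell$--torsion line bundle is given by a $\Q$--divisor $D$ of degree zero, with fractional part at the branches of the nodes. Its cohomology is that of $\cO(\lfloor D\rfloor)$. The fractional parts are opposite at the two branches of a node. They form the \emph{flow} of the bundle on the dual graph $\Gamma$. On each geometric fiber there is an exact sequence \cite[Section 3]{Chi}
$$0\to\Pic(\text{coarse curve})[\ell]\to\Pic(\text{twisted curve})[\ell]\to H_1(\Gamma,\tfrac1\ell\Z/\Z)\to0.$$
So the middle group has order $\ell^{2g}$. The bundles with a given flow restrict on any component to a coset of the $\ell$--torsion of its Jacobian, taking each value equally often.

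The $\ell$--torsion bundles on the whole family restrict bijectively to those on every geometric fiber. For the closed fiber this is proper base change. For the other fibers it follows by counting, because a nontrivial torsion bundle has $H^0=0$, and this condition is open.

Frobenius is bijective on the contribution of a node to the normalization sequence. Thus a bundle on a fiber is good if and only if it is good on every normalized component. Call a real number $x$ \emph{small} if $|x|<1/p$, and \emph{large} if $1/p<|x|<2/p$. Part (2) below is the familiar obstruction of \cite{Bouw}.

\begin{lemma}\label{digits}
On a component $Y$, let $D=D_0+\sum x_\nu P_\nu$, where $D_0$ is integral of degree zero and $\sum x_\nu=0$.
\begin{enumerate}
\item Suppose all $x_\nu$ are small, except possibly for two large ones of opposite signs. Then the bundle is good for $D_0$ outside a proper closed subset of $\Pic^0(Y)$, which depends only on the pointed curve. If $Y$ is rational, the bundle is always good.
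\item If one $x_\nu$ is large and the others are small, then the bundle is not good.
\end{enumerate}
\end{lemma}

\begin{proof}
We examine Frobenius $\cO(\lfloor D\rfloor)\to\cO(\lfloor pD\rfloor)$. A small $x_\nu\ge0$ contributes nothing. A small $x_\nu<0$ contributes $-P_\nu$ to both sides, and can be dropped because Frobenius is bijective on the fiber at $P_\nu$. In (1), what remains is either $\cO(D_0)\to\cO(pD_0)$, or $M\to M^p(P_0+(p-2)P_1)$ with $M=\cO(D_0-P_1)$, where $x_0>0>x_1$ are the large coefficients. Apply Theorem \ref{theta}. In (2), the degrees of the two sides differ by one.
\end{proof}

\subsection{Albanese varieties}
Write $V\to\Alb(V)$ for Serre's universal morphism to a semiabelian variety \cite{Ser59}. The following lemma is standard in the theory of $1$--motives. We include the reduction to the classical case.

\begin{lemma}\label{alb}
Let $V$ be a normal variety. A morphism $V\to S$ to a semiabelian variety is injective on $H^1(-,\Q_\ell)$ if the differences of its values generate $S$. For $S=\Alb(V)$, it is bijective on $H^1(-,\Q_\ell)$.
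\end{lemma}

\begin{proof}
Injectivity holds because a sum of differences $V^{2r}\to S$ is dominant. Bijectivity is classical for an open subset of a smooth projective variety; see \cite{SS}. In general, take an alteration $Z\to V$ with $Z$ of this kind, and a finite group $\Gamma$ such that $Z/\Gamma\to V$ is generically radicial \cite[Theorem 7.3]{dJ}. The latter map has connected fibers.

Let $S_0\subset\Alb(Z)$ be generated by the $(\gamma-1)\Alb(Z)$ for $\gamma\in\Gamma$, and by the differences of points on irreducible curves contracted in $V$. Every class from $V$ vanishes on $S_0$, so it comes from $\Alb(Z)/S_0$. After an isogeny, the map $Z\to\Alb(Z)/S_0$ is $\Gamma$--invariant, and hence constant on the fibers over $V$. After a further power of Frobenius, it descends to the normal variety $V$. This proves surjectivity.
\end{proof}

\section{Profinite correspondence of local fields}\label{Sec-local}
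In this section, we recover a local field from its Galois group and its conductors.

\begin{lemma}\label{local}
Let $K_A=k_A((t))$ and $K_B=k_B((t))$. Let $\Psi$ be an isomorphism of their absolute Galois groups such that $\psi\colon H(L_A)\to H(L_B)$ preserves conductors for all corresponding finite separable extensions. Then there is a unique valuation-preserving equivariant isomorphism $\theta\colon K_A^\sep\to K_B^\sep$.
\end{lemma}

On both separable closures, let $\deg$ be minus the valuation, with $\deg t^{-1}=1$, and put $\deg^+=\max(\deg,0)$. Let $q$ range over the powers of $p^2$. Fix $y_0\in K_A^\sep$ with $y_0^{p^2}-y_0=t^{-1}$.

\begin{lemma}\label{Lambda}
There is an embedding $\iota$ of $\overline\F_p\subset k_A$ into $k_B$ with the following property. For every $q$ and every finite Galois extension $L_A\ni y_0$ of $K_A$, there is an additive equivariant map $\Lambda\colon L_A\to K_B^\sep$ such that
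\begin{enumerate}
\item $\Lambda(1)=1$, and $\Lambda(wz)=\iota(w)\Lambda(z)$ for $w\in\F_q$;
\item $\deg\Lambda(z)\le p\deg^+z$ whenever $\deg z\le1$, and $\deg\Lambda(y_0)=1/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The embeddings that work for $(q,L_A)$ form a closed subset of a profinite set, and this subset shrinks as $(q,L_A)$ grows. So we may fix $(q,L_A)$.

Let $D=t\,d/dt$, which commutes with the Galois action. For $L=L_A$ or $L_B$, of degree $e$, choose a uniformizer $u$ and put $\kappa_L=\deg(Du/u)$. For $\xi\in H(L)$, let $\partial\xi$ be $D$ applied to the reduced representative. The map $\partial$ is additive, and
\begin{equation}\label{partial}
\deg\partial\xi=\frac{\mathrm{cond}(\xi)}e+\kappa_L\quad(\xi\ne0),\qquad
\deg(\partial[x]-Dx)\le\frac{\deg^+x}p+\kappa_L.
\end{equation}
The inequality holds because $x$ differs from its reduced representative by $\wp(h)$ with $\deg h\le(\deg^+x)/p$, and $D\wp(h)=-Dh$.

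For a large integer $M$ prime to $p$, put $\lambda_0(z)=\partial\psi[z^pt^{-M}]\in L_B$. Note that $D(z^pt^{-M})=-Mz^pt^{-M}$. With $M'=M+\kappa_{L_B}-\kappa_{L_A}$, the hypothesis and \eqref{partial} give, for $\deg z\le1$,
\begin{equation}\label{lam}
\deg\lambda_0(z)\le M'+p\deg^+z,\quad\text{with equality if }\deg z\ge0.
\end{equation}
The reduced representative of $\psi[z^pt^{-M}]$ has degree at most $M+p$. Applying \eqref{partial} to its conjugates, we find that $\lambda_0(\gamma z)-\Psi(\gamma)\lambda_0(z)$ has degree at most $M/p+1+\kappa_{L_B}$. Fix $c\in L_B$ of trace $1$, independent of $M$, and put
$$\lambda(z)=\sum_{\gamma\in\Gal(L_A/K_A)}\Psi(\gamma)\big(c\,\lambda_0(\gamma^{-1}z)\big).$$
This map is equivariant. It differs from $\lambda_0$ by terms of degree at most $M/p+O(1)$ when $\deg z\le1$, so it also satisfies \eqref{lam} for large $M$. As $\lambda(1)\in K_B$, the number $M'$ is an integer.

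Write $\lambda=\sum_\iota\lambda_\iota$, where $\iota$ runs over the embeddings of $\F_q$ and $\lambda_\iota(z)=-\sum_{w\in\F_q^\times}\iota(w)^{-1}\lambda(wz)$. Each $\lambda_\iota$ is equivariant and $\iota$--linear, and obeys the upper bound in \eqref{lam}. Choose $\iota$ with $\deg\lambda_\iota(y_0)=M'+1/p$.

The character $\chi(\gamma)=\gamma y_0-y_0$ is a linear combination of $\F_p$--valued characters of conductor $1$. So there is $y'\in K_B^\sep$ with $\deg y'\le1/p$ and $\Psi(\gamma)y'-y'=\iota\chi(\gamma)$. Then $\lambda_\iota(y_0)-y'\lambda_\iota(1)$ lies in $K_B$. If $\deg\lambda_\iota(1)\le M'-1$, this element would have the nonintegral degree $M'+1/p$. Hence $\deg\lambda_\iota(1)=M'$, and $\Lambda=\lambda_\iota/\lambda_\iota(1)$ works.
\end{proof}

\begin{lemma}\label{Phi}
There is a map $\Phi\colon K_A\to K_B$, additive modulo $k_B[[t]]$, such that $[\Phi f]=\psi[f]$, $\deg\Phi f\le p\deg^+f$, $\deg\Phi(t^{-1})=p$, and
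\begin{equation}\label{almost}
\deg\big(\Phi(fg)-\Phi f\cdot\Phi g\big)\le p\max(\deg f,\deg g)\qquad\text{if }\deg f,\deg g\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Take $q>p\deg^+f$, a root $y_f$ of $y^q-y=f$, and a map $\Lambda$ defined at $y_f$. Put $y'_f=\Lambda(y_f)$ and $\Phi f=(y_f')^q-y'_f$. If $\gamma y_f=y_f+w$, then $\Psi(\gamma)y'_f=y'_f+\iota(w)$. So $\Phi f$ lies in $K_B$, has degree at most $p\deg^+f$, and defines the $\F_q$--valued character transported from that of $f$ by $\Psi$ and $\iota$. By taking traces, the same holds for every subfield of $\F_q$.

Two elements of degree less than $q$ with the same $\F_q$--valued character agree modulo $k_B[[t]]$. Hence, modulo $k_B[[t]]$, the element $\Phi f$ is independent of all choices and additive in $f$. Taking $q=p^2$ shows $\deg\Phi(t^{-1})=p$.

For \eqref{almost}, let $m=\max(\deg f,\deg g)$ and $q>2pm$. Put $z=y_fy_g-y_{fg}$. Then $z^q-z=fy_g+gy_f$, so $q\deg^+z<m+1/p$. By Lemma \ref{Lambda}(1), the element $\Lambda(y_fy_g)-y'_fy'_g$ is Galois invariant. Its degree is less than $1$, hence at most $0$. Therefore $z'=y'_fy'_g-y'_{fg}$ satisfies $q\deg^+z'<pm+1$. Now
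$$\Phi f\cdot\Phi g-\Phi(fg)=(z')^q-z'-\Phi f\cdot y'_g-\Phi g\cdot y'_f.$$
The right side has degree less than $pm+1$, and the left side lies in $K_B$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Put $s_n=\Phi(t^{-n})$. By \eqref{almost} and induction, $\deg s_n=pn$. For $x\ne0$ and large $n\le n'$, both $\Phi(xt^{-n})s_{n'}$ and $\Phi(xt^{-n'})s_n$ agree with $\Phi(xt^{-n-n'})$ up to degree $p(n'+|\deg x|)$. So the limit
$$\Theta(x)=\lim_{n\to\infty}\Phi(xt^{-n})/s_n$$
exists. It is additive. It is multiplicative by \eqref{almost}, applied to the pairs $(xt^{-n},x't^{-n})$ and $(t^{-n},t^{-n})$. We have $\deg\Theta x\le p\deg x$, and equality follows by considering $1/x$. Also $\Theta f\equiv\Phi f$ modulo $k_B[[t]]$ by \eqref{almost}, so $[\Theta f]=\psi[f]$. Finally $\Theta(k_A)\subset k_B$, since $k=\bigcap_nK^{p^n}$.

If $D\Theta(t)\ne0$, then \eqref{partial} shows that $\Theta(t^{-M})$ has conductor $pM-O(1)$ for $p\nmid M$. But its conductor is $M$. So $\Theta(t)$ is a $p$th power, and $\theta_K=\Theta^{1/p}$ is a valuation-preserving embedding of $K_A$ in $K_B$ that induces $\psi$. It is onto, because $\psi$ is onto on classes of conductor $1$. In the same way we get $\theta_L\colon L_A\to L_B$ for every finite separable extension.

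Next, let $\tau$ be a valuation-preserving automorphism of $k((t))$ such that all $[\tau f]-[f]$ lie in a finite group. We claim $\tau=1$. Let $c$ be the leading coefficient of $\tau(t^{-1})$. Then $c\tau(a)=a$ for $a$ in a subgroup $S\subset k$ of finite index. For $b\in k^\times$ we have $S\cap b^{-1}S\neq0$, so $\tau(b)=b$. By Lemma \ref{indep}, $\tau f-f$ never has a pole. Taking $f=t^{-n}$ and $t^{-n-1}$ for large $n$ gives $\tau t=t$.

The claim makes $\theta_L$ unique. For Galois $L'/L$, the map $\theta_{L'}$ is therefore equivariant. Its restriction to $L_A$ induces $\psi$ modulo the finite kernel of $H(L_B)\to H(L'_B)$, so it equals $\theta_L$ by the claim. The union of the $\theta_L$ is the required $\theta$, and it is unique.
\end{proof}

\section{Delta equals zero}\label{Sec-delta}
In this section, we obtain the first global information about curves, in the following setting.

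\begin{convention}\label{setting}
Let $U_A$ and $U_B$ be smooth affine curves, and fix a cusp $x_0$ of $U_A$. Lemmas \ref{conductors} and \ref{local} give an isomorphism $\theta$ of local fields at every pro-cusp over $x_0$. By uniqueness these are conjugate, so they induce the same isomorphism $k_A\cong k_B$. We use it to write $k_A=k_B=k$. For a cusp $y$ over $x_0$ of a cover $Y_A$, we denote the corresponding cusp of $Y_B$ also by $y$, and identify the two local fields with one field $k((t))$ by $\theta$. For a form regular at $y$, put $\omega(y)=\Res_y(\omega/t)$.
\end{convention}

\begin{lemma}\label{delta}
Let $Y_A$ be a cover of genus $g\ge2$, with a cusp $y$ over $x_0$. Then $\delta(\omega)=\omega(y)-(\psi\omega)(y)$ vanishes for all $\omega\in\Olog(Y_A)$.
\end{lemma}

\begin{proof}
Only $t$ modulo $t^2$ matters here, so we take $t$ to be a rational function on each curve. Write $N=H^1(Y,\F_p)$. Suppose $\delta\neq0$, and choose $0\ne n\in N_A$ annihilating $\ker\delta$. Call a pair $\boldsymbol\omega=(\omega_1,\omega_2)$ in $\Olog(Y_A)$ \emph{relevant} if $\langle n,\omega_1\rangle\ne0$. In that case $\delta(\omega_1)\ne0$.

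\emph{Step 1: The defect.}
Let $G\subset H^1(Y-y,\F_p)$ consist of the classes $[f]$ with $f=a/t+\wp(h)$ in $K_y$, for some $a\in k$. Put $z_\omega[f]=\Res_y(h\omega)$, which is well defined by the residue theorem. By \eqref{reswp}, $\wp(z_\omega)=-a\,\omega(y)$. By \eqref{ASseq} and duality, the coordinates $(a,z)$ identify $G$ with the algebraic group defined by these equations. It is an extension of $k$ by $N$.

The abstract isomorphism $\psi\colon G_A\to G_B$ preserves $a$. The difference $z_\omega[f]-z_{\psi\omega}(\psi[f])$ vanishes on $N_A$, so it is an additive function $\varepsilon_\omega(a)$. Put $\varepsilon_{\boldsymbol\omega}(a_1,a_2)=\varepsilon_{\omega_1}(a_1)+\varepsilon_{\omega_2}(a_2)$. Its graph has index $p$ in the algebraic group
$$\wp(z)=-\delta(\omega_1)a_1-\delta(\omega_2)a_2.$$
For relevant $\boldsymbol\omega$ this group is connected, so the graph contains no constructible set of dimension $2$.

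Call an irreducible closed set $Z\subset k^2$ \emph{special} if $\{0\}\subsetneq Z$ and, for some relevant $\boldsymbol\omega$, the graph of $\varepsilon_{\boldsymbol\omega}$ over a dense open subset of $Z$ is constructible. Then $Z$ is a curve. Two distinct irreducible curves through $0$ have a dense sum, so each $\boldsymbol\omega$ accounts for at most one $Z$. Thus there are only finitely many special curves. We will contradict this.

\emph{Step 2: Jump loci.}
For $\mathbf f\in G^2$ with $a_1,a_2$ independent over $\F_p$, let $Y_{\mathbf f}\to Y$ be the associated $\F_p^2$--cover. It has genus $g'=p^2g$. For each prime $\ell\ne p$, use Theorem \ref{theta} and Lemma \ref{count} to choose a torsion bundle $\xi$ on $Y_A$, of order prime to $p$ and with $\xi^\ell$ nontrivial, such that
\begin{equation}\label{xi}
\xi^{p^i}\otimes L\text{ is good for all }i\text{ and all }L\in\Pic(Y_A)[\ell].
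\end{equation}
Transport $\xi$ to $Y_B$ as a character. On each side, let $\mathcal Z\subset G^2$ be the set of $\mathbf f$ as above such that $\xi\otimes L$ is not ordinary for some $L\in\Pic(Y_{\mathbf f})[\ell]$. The curves and bundles vary in families of finite type. So $\mathcal Z$ is constructible, and its formation commutes with extension of $k$. Since ordinariness is group theoretic, $\psi(\mathcal Z_A)=\mathcal Z_B$.

For $\mathbf a\in k^2$, let $S_{\mathbf a}\subset N_A^2$ be the stabilizer of the fiber of $\mathcal Z_A$ over $\mathbf a$. Consider the constructible set of pairs $(\mathbf f_A,\mathbf f_B)$ over a common $\mathbf a$ such that
$$\mathbf f_A+\mathbf n\in\mathcal Z_A\iff\mathbf f_B+\psi\mathbf n\in\mathcal Z_B\qquad\text{for all }\mathbf n\in N_A^2.$$
This condition says exactly that $\psi^{-1}\mathbf f_B-\mathbf f_A\in S_{\mathbf a}$. If $\boldsymbol\omega$ annihilates $S_{\mathbf a}$, then any such pair computes $\varepsilon_{\boldsymbol\omega}(\mathbf a)$. So the graph of $\varepsilon_{\boldsymbol\omega}$ is constructible over the constructible set of these $\mathbf a$. If $(n,0)\notin S_{\mathbf a}$, some relevant $\boldsymbol\omega$ annihilates $S_{\mathbf a}$. Therefore an irreducible closed $Z\supsetneq\{0\}$ is special if $(n,0)\notin S_{\mathbf a}$ at its geometric generic point. From now on we work only on $Y=Y_A$.

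\emph{Step 3: Two degenerating families.}
Let $R=k[[\alpha,\beta]]$. For $b$ in the maximal ideal, Frobenius minus $1$ is bijective on $H^1(Y,\cO)\otimes bR$. So there are $f_b\in\cO(Y-y)\otimes bR$ and $h_b\in bR[t^{-1}]$ with $f_b-b/t-\wp(h_b)$ regular along $y$. For $\nu\in\{0,n\}$, represented by a function on $Y-y$, put
$$\mathbf f(\nu)=(f_{\alpha^p\beta}+\nu,\ f_\beta).$$
These two points lie over $\mathbf a=(\alpha^p\beta,\beta)$, and they differ by $(n,0)$.

We extend $Y_{\mathbf f(\nu)}$ to a nodal curve $\mathcal Y(\nu)$ over $R$, smooth where $\alpha\beta\ne0$. Blow up the ideal $(t,\beta)$ at $y$ in $Y\times\operatorname{Spec}R$, introducing $w=\beta/t$. Normalize in the extension defined by $f_\beta$. \'Etale locally near $y$, this extension is $\wp(v)=w$. So it is \'etale away from the section $w=\infty$, and smooth over $R$ along that section, with parameter $1/v$. \'Etale locally near $y$, the first coordinate of $\mathbf f(\nu)$ is equivalent to
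$$\alpha^pw=\wp(\alpha v)+(\alpha-\alpha^p)v.$$
So we repeat the construction: blow up $(1/v,\alpha)$ along the section, and normalize in the extension defined by the first coordinate. The nodes have smoothing parameters $\beta$ and $\alpha-\alpha^p$.

The closed fiber contains a line $Q$, meeting lines $P_0,\dots,P_{p-1}$ once each. For $\nu=0$, each $P_i$ also meets $p$ copies of $Y$ of its own, and the dual graph is a tree. For $\nu=n$, there are instead $p$ copies $T_0,\dots,T_{p-1}$ of the connected \'etale cover $Y_n$, and each $T_j$ meets each $P_i$ once. We also need the geometric generic fibers of $\mathcal Y(n)$ over the two axes. Over $\beta=0$, the fiber consists of the $T_j$ and one rational curve, meeting at the $p^2$ nodes $P_i\cap T_j$. Over $\alpha=0$, it consists of $Q$ and the smooth connected curve $T=Y_{f_\beta}\times_YY_n$, meeting at the $p$ nodes $Q\cap P_i$.

Pass to $R_\ell=k[[\alpha^{1/\ell},\beta^{1/\ell}]]$ and to the twisted curves of Section \ref{twisted}. Let $L$ be an $\ell$--torsion bundle. The torsion bundles $M=\xi\otimes L$ and $M^p$ are nontrivial on the closed fiber. So their $H^1$ are free of rank $g'-1$ and commute with base change. The determinant $h_L\in R_\ell$ of Frobenius vanishes exactly where $M$ is not good.

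On $\mathcal Y(0)$ all flows vanish. By \eqref{xi}, every $\xi^{p^i}\otimes L$ is good on the closed fiber, hence on all fibers. Thus $\mathbf f(0)\notin\mathcal Z_A$ at every geometric point with $\alpha\beta\neq0$.

\emph{Step 4: Many jumps on $\mathcal Y(n)$.}
A real flow on the closed fiber is given by numbers $x_{ij}$, attached to the branch of $P_i$ at $T_j$, with $\sum_ix_{ij}=0$ for each $j$. The branch of $Q$ at $P_i$ then carries $c_i=\sum_jx_{ij}$. Consider the open set of flows such that all $x_{ij}$ are small, $c_0>0>c_1$ are large, and the other $c_i$ are small. It is nonempty: take $x_{00}=x_{01}=3/(4p)$ and $x_{10}=x_{11}=-3/(4p)$, with all other entries zero. It injects into the torus of flows modulo $\Z$. So there is $c>0$ such that, for large $\ell$, at least $2c\,\ell^{2g'}$ bundles $L$ have their flow in this set.

For such $L$, Lemma \ref{digits}(2) applies to $P_0$, so $h_L$ vanishes at the closed point. Over either axis, Lemma \ref{digits}(1) applies to every component of the generic fiber. By Lemma \ref{count}, applied to the Jacobians of $T$ and the $T_j$, only $O(\ell^{2g'-2})$ of these $h_L$ vanish identically on an axis. Hence, for large $\ell$, at least $c\,\ell^{2g'}$ bundles $L$ have $h_L$ in a height one prime $\mathfrak p\subset R_\ell$ with $\alpha\beta\notin\mathfrak p$.

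\emph{Step 5: The contradiction.}
At such a prime, $\mathbf f(n)\in\mathcal Z_A$ and $\mathbf f(0)\notin\mathcal Z_A$. By Step 2, the Zariski closure in $k^2$ of the point $(\alpha^p\beta,\beta)\bmod\mathfrak p$ is special. The equations of the special curves pull back to nonzero elements of $R$. So $\mathfrak q=\mathfrak p\cap R$ lies in a finite set of height one primes, independent of $\ell$.

Fix such a $\mathfrak q$. If $\ell$ exceeds the valuation of $\beta$ in the normalization of $R/\mathfrak q$, then every prime of $R_\ell$ over $\mathfrak q$ has residue degree at least $\ell$. So there are at most $\ell$ of them. At each one, the geometric fiber is the same smooth curve, which does not depend on $\ell$. By Theorem \ref{theta} and Lemma \ref{count}, each of these primes contains $h_L$ for only $O(\ell^{2g'-2})$ bundles $L$. We obtain $c\,\ell^{2g'}=O(\ell^{2g'-1})$, which is absurd.
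\end{proof}

\section{Profinite correspondence of curves}\label{Sec-curves}
In this section, we prove the one-dimensional case of Theorem \ref{main_affine_EZ} (Lemma \ref{curves}). The first step passes from the values of forms to their entire expansions.

\begin{lemma}\label{expansions}
Under Convention \ref{setting}, let $Y_A$ be a cover of genus at least $2$, with distinct cusps $x,x'$ over $x_0$. Then there is $c\in\F_p^\times$ such that $\omega=c\,\psi\omega$ in the local field at $x$, for all $\omega\in\Olog(Y_A)$.
\end{lemma}

\begin{proof}
Let $k((t))$ and $k((s))$ be the local fields at $x$ and $x'$. Fix $\omega_A\ne0$, and put $\omega_B=\psi\omega_A$. On either curve, an \emph{$x$--triple} $(f,\eta_f,y_f)$ consists of a function and a form regular on $Y-x$, and a series $y_f\in k[[s]]$, such that
$$C\eta_f-\eta_f=C(f\omega),\qquad\wp(y_f)=f.$$
Then $\omega_f=y_f\omega+\eta_f$ is fixed by $C$. Since $C-1$ is surjective on $H^0(\Omega(Mx))$ for $M\ge0$, every $f$ extends to a triple, and it does so in finitely many ways. Define $x'$--triples $(g,\eta_g,y_g)$ and forms $\omega_g$ symmetrically. We have the reciprocity law
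\begin{equation}\label{recip}
\Res_x(f\omega_g)+\Res_{x'}(g\omega_f)=-\wp\big(\Res_x(y_g\eta_f)+\Res_{x'}(y_f\eta_g)\big).
\end{equation}
Indeed, $\Res_x(y_g^p\eta_f)=\Res_x(y_gC\eta_f)^p=\Res_x(y_g\eta_f)^p+\Res_x(y_g^pf\omega)$. So the form $fg\omega-f\eta_g-g\eta_f$ has residue $-\Res_x(f\omega_g)-\wp(\Res_xy_g\eta_f)$ at $x$. Its residue at $x'$ is symmetric, and the two add up to zero.

We claim that $\omega_{f_A}(x')-\omega_{f_B}(x')$ takes finitely many values on pairs of $x$--triples with the same class in $H(k((t)))$. Among triples with trivial local class, those of the form $(\wp h,-h\omega,h)$, with $h\in\cO(Y-x)$, have finite index and satisfy $\omega_f=0$. So it suffices to find, for each triple on $Y_A$ with nontrivial local class, one partner with the same value.

The curve $\wp(y)=f_A$ has a single point over $x$, so $y\omega_A+\eta_{f_A}$ is a regular form on it. The deck transformation $y\mapsto y+1$ adds $\omega_A$ to this form. Let $f_B$ represent $\psi[f_A]$. Then $\psi$ carries our form to one of the shape $y\omega_B+\eta_{f_B}$ on $\wp(y)=f_B$. The series $y_{f_A}$ selects a cusp over $x'$, and the corresponding cusp selects $y_{f_B}$. Lemma \ref{delta} at that cusp proves the claim.

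Fix $m$, and let $\mathbb A$ be the space of reduced representatives $r$ of pole order at most $m$ at $x$. Consider tuples consisting of $r\in\mathbb A$, an $x$--triple on each curve, and $h_A,h_B\in t^{-1}k[t^{-1}]$, such that $f-r-\wp(h)$ is regular at $x$ on each side. Bound all pole orders by a large constant. The tuples then form an algebraic group, whose identity component $\mathcal A$ maps onto $\mathbb A$. By the claim, $\omega_{f_A}(x')=\omega_{f_B}(x')$ on $\mathcal A$. Define a connected group $\mathcal B$ in the same way, using $x'$--triples and the representatives $a/s$ with $a\in k$.

Subtract the two instances of \eqref{recip} and apply \eqref{reswp}. The terms $a\,\omega_f(x')$ cancel, and we obtain
$$\Res_x\big(r\,(\omega_{g_A}-\omega_{g_B})\big)\in\wp\big(\cO(\mathcal A\times\mathcal B)\big).$$
At each point of $\mathcal B$, the left side is a linear form on $\mathbb A$ whose Artin--Schreier class dies in $k(\mathcal A)$. Distinct linear forms have distinct classes, and only finitely many classes die in a finitely generated field extension. As $\mathcal B$ is connected, the linear form is always zero. Since $m$ is arbitrary and $\omega_{g_A}-\omega_{g_B}$ is regular and fixed by $C$, we conclude that on $\mathcal B$,
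\begin{equation}\label{same}
y_{g_A}\omega_A+\eta_{g_A}=y_{g_B}\omega_B+\eta_{g_B}\quad\text{in }k((t))\,dt.
\end{equation}

Take two points of $\mathcal B$ whose coordinates $a$ are independent over $\F_p$. The two series $y_{g_A}$ and $1$ are linearly independent over $k(Y_A)$, so the ratio of the two forms \eqref{same} is nonconstant. This ratio is algebraic over both $k(Y_A)$ and $k(Y_B)$. Hence the compositum $E$ of these fields in $k((t))$ is finite over each of them. Now choose a point of $\mathcal B$ with $y_{g_A}\notin E$. By \eqref{same}, $E(y_{g_A})=E(y_{g_B})$. Apply the automorphism $y_{g_A}\mapsto y_{g_A}+1$ of this field to \eqref{same}, and subtract. This gives $\omega_A=c\,\omega_B$ with $c\in\F_p^\times$. By linearity, $c$ does not depend on $\omega_A$.
\end{proof}

\begin{lemma}\label{curves}
Let $U_A$ and $U_B$ be smooth affine curves. For every isomorphism $\Psi\colon\Pi_A\to\Pi_B$, there is a unique equivariant field isomorphism $\tK_A\to\tK_B$. It maps $k_A$ onto $k_B$, and $\tO_A$ onto $\tO_B$.
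\end{lemma}

\begin{proof}
We first show that $\tK$ is generated over $k$ by the ratios of forms in the groups $\Olog(Y)$. Let $Y$ be a cover of genus at least $5$. For a nontrivial $\xi\in\Pic^0(Y)$, the bundle $\Omega\otimes\xi^{-1}$ is very ample unless $\xi$ is a difference of two effective divisors of degree $2$. By Theorem \ref{theta} and Lemma \ref{count}, some ordinary $\xi$ makes it very ample. By duality, $C$ is bijective on the sum of the spaces $H^0(\Omega\otimes\xi^{-p^i})$, viewed as forms on the cyclic cover defined by $\xi$. So this sum is spanned by forms fixed by $C$, and their ratios generate a field containing $k(Y)$.

Fix a pro-cusp over $x_0$, with its local isomorphism $\theta$. By Lemma \ref{expansions}, $\theta(\omega/\omega')=\psi\omega/\psi\omega'$ on all large Galois covers. So $\theta$ maps $\tK_A$ onto $\tK_B$, and it is equivariant for all of $\Pi_A$ because $\psi$ is. It preserves the ramified places, so it maps $\tO_A$ onto $\tO_B$.

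Any equivariant isomorphism preserves the constants $\bigcap_nk(U)^{p^n}$, and matches pro-cusps according to their inertia groups. So it equals $\theta$, by the uniqueness in Lemma \ref{local}.
\end{proof}

\section{Profinite correspondence of pencils}\label{Sec-pencils}
In this section, $U$ is a normal variety of any dimension, and cohomology has coefficients in $\Q_\ell$. A \emph{pencil} is a subfield $E\subset\tK$ that is the algebraic closure of $k(f)$ in $\tK$, for some nonconstant $f\in\tO$. If $f\in\cO(V)$, then $V$ maps to the normalization of the $f$--line in $E\cap k(V)$. The image is a smooth affine curve $C_V$. Let $N_E\subset\Pi$ be the subgroup fixing $E$ pointwise. We show that $\Psi$ matches these subgroups (Lemma \ref{pencils}).

\begin{lemma}\label{pencil_structure}
Let $E$ be a pencil. For all sufficiently large covers $V$, the field $E$ is the union of the function fields of the covers of $C_V$. Thus $\Pi_V/(N_E\cap\Pi_V)=\pi_1(C_V)$. Moreover, $H^1(N_E\cap\Pi_V)$ is finite dimensional.
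\end{lemma}

\begin{proof}
Start with one cover $V_0\to C_0=C_{V_0}$. The field $k(C_0)$ is algebraically closed in $k(V_0)$ and has transcendence degree one. So the extension is regular, and the map is smooth on a dense open set. For each $c\in C_0$, there is a finite extension $L_c$ of the complete local field at $c$, and an $\cO_{L_c}$--point of $V_0$ over $C_0$. For all but finitely many $c$ we may take the trivial extension. These points lift to every cover of $V_0$. So the inertia groups of $E/k(C_0)$ over $C_0$ are finite, and they are trivial over almost all points.

Choose a finite Galois subextension $E'$ into whose group they inject. If $k(V)\supset k(V_0)E'$, then $E$ is unramified over $C_V$. Conversely, every cover of $C_V$ pulls back to a cover of $V$, so its function field lies in $E$.

By regularity, $\tK\cap k(V)E^\sep=k(V)E$. So the fundamental group of the geometric generic fiber of $V\to C_V$ maps onto $N_E\cap\Pi_V$. That fiber has finite dimensional $H^1$.
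\end{proof}

The converse is the main point in dimensions greater than one.

\begin{lemma}\label{CdF}
Let $N\subset\Pi$ be a closed normal subgroup with $H^1(N)$ finite dimensional. Suppose that $Q=\Pi/N$ is isomorphic to the fundamental group of a smooth affine curve in characteristic $p$. Then there is a pencil $E$ such that $N$ contains an open subgroup of $N_E$.
\end{lemma}

\begin{proof}
We may replace $Q$ by an open subgroup, and $U$ by the corresponding cover. So we may assume that the curve has genus at least $2$. Since $H^1(N)$ is finite dimensional, we may also assume that $Q$ fixes every class in $H^1(N)$ that has an open stabilizer.

For a nontrivial finite quotient $G=Q/Q'$, let $V_G\to U$ be the associated cover, and let $e_G=|G|^{-1}\sum_{\gamma\in G}\gamma$. By inflation and restriction, $G$ acts trivially on $H^1(V_G)/H^1(Q')$. Hence
$$W_G:=(1-e_G)H^1(V_G)=(1-e_G)H^1(Q').$$
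The second description shows that $G$ acts faithfully on $W_G$. It also shows that cup products of classes in $W_G$ vanish, since $Q'$ has cohomological dimension one. The first description shows that $W_G$ is algebraic. Namely, let $S_G$ be the quotient of $\Alb(V_G)$ by the image of $\sum\gamma$. By Lemma \ref{alb}, the map $a_G\colon V_G\to S_G$ identifies $H^1(S_G)$ with $W_G$. If $G'$ is a finer quotient, then $W_G\subset W_{G'}$, and $S_{G'}$ maps onto $S_G$.

\emph{Some $S_G$ is not proper.}
Suppose otherwise, and fix $G$. Choose an alteration $Z\to V_G$ with a smooth projective compactification $\overline Z$. The map to $S_G$ extends to $\overline Z$. Let $F$ be the maximal pro-$\ell$ quotient of $Q'$, which is free and nonabelian. If $\pi_1(Z)\to F$ factored through $\pi_1(\overline Z)$, then $H^2(S_G)=\bigwedge^2H^1(S_G)$ would map to zero in $H^2(\overline Z)$. This is impossible, since an ample class has nonzero pullback under a nonconstant map. By purity, some inertia element along a boundary divisor therefore has image $\tau\ne1$ in $F$.

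The Frattini subgroup of $\overline{\langle\tau\rangle}$ is the intersection of the Frattini subgroups of the open subgroups containing $\tau$. So $\tau$ belongs to a basis $\tau,\tau_2,\dots$ of some open subgroup $F'$. Let $F''$ be the kernel of the map $F'\to\Z/\ell$ dual to $\tau_2$. Then $\tau$ and $\tau_2\tau\tau_2^{-1}$ belong to a basis of $F''$. Subtracting from the class dual to $\tau$ its conjugate by $\tau_2$, we obtain a class in $H^1(F'')$ that is nonzero on $\tau$ and has zero corestriction to $F'$. For a fine enough $G'$, it restricts to a class in $W_{G'}$ that is nonzero on a power of our inertia element. But classes from an abelian variety vanish on inertia groups, by the valuative criterion of properness. This is a contradiction.

\emph{If $S_G$ is not proper, then the closure $X_G$ of $a_G(V_G)$ in $S_G$ is an affine curve.}
Write $S=S_G$, with maximal torus $\mathbb G_m^d$. Compactify $S$ to the associated $(\mathbb P^1)^d$--bundle $\overline S$ over its abelian quotient. Choose the alteration so that $Z\to S$ extends to $\overline Z\to\overline S$. The image meets the boundary divisor $\partial S$. Otherwise $\overline Z$ would map to a translate of an abelian subvariety of $S$, whereas $X_G$ generates $S$.

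Let $D$ be an irreducible component of the preimage of $\partial S$, with local equation $s$. Near the generic point of $D$, the map $Z\to S$ is the product of a regular map and $r(s)$, for a nonzero cocharacter $r$ of $\mathbb G_m^d$. Let $T$ be the smallest coordinate subtorus containing the image of $r$. Then a dense open subset $D^\circ\subset D$ maps to a stratum of $\partial S$ isomorphic to $S/T$. Choose $u\in H^1(S)$ that is nonzero on $r$, so that $u$ has nonzero residue along $D$. For $v\in H^1(S/T)$,
$$0=\operatorname{res}_D(u\cup v)=\pm\operatorname{res}_D(u)\cdot v|_{D^\circ}.$$
So $D^\circ\to S/T$ is zero on $H^1$, and hence constant by Lemma \ref{alb}. Thus the closure of $X_G$ in $\overline S$ meets the Cartier divisor $\partial S$ in a nonempty finite set. Hence $X_G$ is a curve, and it is not proper.

\emph{Conclusion.}
For all fine enough $G$, the field $k(X_G)$ lies in a pencil $E_G$. Suppose $E_G\ne E_{G'}$ for a finer $G'$. Then $V_{G'}$ dominates the product of the normalizations of $X_G$ and $X_{G'}$. This forces $W_G\cap W_{G'}=0$, which is false. So $E=E_G$ does not depend on $G$. An element of $N_E$ fixes $k(X_G)$, so it acts trivially on $W_G$, and is trivial in $G$. As this holds for all fine $G$, the element lies in $N$.
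\end{proof}

\begin{lemma}\label{pencils}
Let $U_A$ and $U_B$ be normal varieties, and let $\Psi\colon\Pi_A\to\Pi_B$ be an isomorphism. There is a unique bijection $E_A\mapsto E_B$ between their pencils such that $\Psi(N_{E_A})$ and $N_{E_B}$ have the same intersection with some open subgroup of $\Pi_B$.
\end{lemma}

\begin{proof}
For closed subgroups, write $N'\preceq N$ if $N$ contains an open subgroup of $N'$. We first note that $N_{E'}\preceq N_E$ implies $E'=E$. Indeed, if $E'\ne E$, then $V\to C_V\times C'_V$ is dominant for large $V$. So $\Pi_V$ has open image in $\pi_1(C_V)\times\pi_1(C_V')$. By Lemma \ref{pencil_structure}, $N_{E'}\cap\Pi_V$ then has infinite image in $\pi_1(C_V)$.

Given $E_A$, Lemmas \ref{pencil_structure} and \ref{CdF}, applied to a large cover, produce $E_B$ with $N_{E_B}\preceq\Psi(N_{E_A})$. By symmetry, there is $E_A'$ with $\Psi(N_{E'_A})\preceq N_{E_B}$. The first paragraph gives $E_A'=E_A$. It also gives uniqueness, and bijectivity follows by symmetry.
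\end{proof}

\section{Main theorems}\label{Sec-main}
In this section, we glue the pencils. Theorems \ref{main_ring} and \ref{main_affine} make Theorems \ref{main_ring_EZ} and \ref{main_affine_EZ} precise. We write $\mathrm{Frob}$ for the automorphism $f\mapsto f^p$ of a perfect ring.

\begin{theorem}\label{main_ring}
Let $U_A$ and $U_B$ be normal varieties over algebraically closed fields $k_A$ and $k_B$. Suppose that $k_A$ has characteristic $p>0$, and that $\cO(U_A)\ne k_A$. Let $\Psi\colon\pi_1(U_A)\to\pi_1(U_B)$ be an isomorphism of profinite groups.

Then $k_B$ has characteristic $p$, and there is an equivariant ring isomorphism
$$\varphi\colon\tO_A^\perf\to\tO_B^\perf,$$
unique up to an integer power of $\mathrm{Frob}$. It maps $k_A$ onto $k_B$, and $\cO(U_A)^\perf$ onto $\cO(U_B)^\perf$.
\end{theorem}

\begin{proof}
By Lemma \ref{indep}, $H^1(U_A,\F_p)$ is infinite. So is $H^1(U_B,\F_p)$, and hence $k_B$ has characteristic $p$.

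Let $E$ be a pencil of $U_A$. By Lemmas \ref{pencil_structure} and \ref{pencils}, $\Psi$ induces an isomorphism between the fundamental groups of the corresponding curves $C_V$, for all large $V$. Lemma \ref{curves} gives a $\Pi_V$--equivariant isomorphism $\varphi_E$ from $E$ onto the corresponding pencil, which preserves regular functions. By uniqueness, it does not depend on $V$, and $\varphi_{\gamma E}=\Psi(\gamma)\varphi_E\gamma^{-1}$ for all $\gamma\in\Pi_A$. Extend $\varphi_E$ to perfections, and let $\sigma_E\colon k_A\to k_B$ be its restriction to the constants. For large $V$, equivariance gives
$$\psi[f]=[\varphi_Ef]\qquad\text{for all }f\in E^\perf\cap\cO(V)^\perf.$$

Let $f$ and $g$ be nonconstant elements of $\tO_A^\perf$, lying in the perfections of distinct pencils $E$ and $E'$. Then $f+g$ belongs to a third pencil $E''$. On a large cover, for all $a\in k_A$,
\begin{equation}\label{three}
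\big[\sigma_{E''}(a)\,\varphi_{E''}(f+g)-\sigma_E(a)\,\varphi_E(f)-\sigma_{E'}(a)\,\varphi_{E'}(g)\big]=0.
\end{equation}
Group the three terms by the class of $\sigma$ modulo powers of Frobenius. By Lemma \ref{indep}, no class can contain just one term. So all the $\sigma_E$ lie in one class. Compose each $\varphi_E$ with the unique power of $\mathrm{Frob}$ that turns $\sigma_E$ into a fixed $\sigma$, and identify $k_A=k_B=k$ by $\sigma$. This does not change any Artin--Schreier class.

Distinct pencils meet in $k$, so the $\varphi_E$ now define an equivariant bijection $\varphi\colon\tO_A^\perf\to\tO_B^\perf$. It satisfies $\varphi(P(f))=P(\varphi f)$ for every polynomial $P$ over $k$. By \eqref{three} and Lemma \ref{indep},
$$c(f,g)=\varphi(f+g)-\varphi f-\varphi g$$
is a constant. So $\varphi$ is $k$--linear modulo constants.

We show $c(f,g)=0$. This is clear unless $f$ and $g$ lie in distinct pencils, in which case $\varphi f$ and $\varphi g$ are algebraically independent. Apply $\varphi$ to the identity
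\begin{equation}\label{polar}
(f+ag)^{p+1}=f^{p+1}+af^pg+a^pfg^p+a^{p+1}g^{p+1}.
\end{equation}
We find that, modulo constants, $(\varphi f+a\varphi g+c(f,ag))^{p+1}$ is a polynomial in $a$ of degree at most $p+1$. Its coefficients at $(\varphi f)^p$ and $(\varphi g)^p$ are $c(f,ag)$ and $a^pc(f,ag)$. So $c(f,ag)$ is a polynomial in $a$ of degree at most one. It vanishes at $a=0$, so $c(f,ag)=a\,c(f,g)$. By symmetry, $c(af,ag)=a^2c(f,g)$. But $c(af,ag)=a\,c(f,g)$ by homogeneity. Hence $c(f,g)=0$.

Now $\varphi$ is $k$--linear, and the coefficient of $a$ in \eqref{polar} gives $\varphi(f^pg)=\varphi(f^p)\varphi(g)$. Every element is a $p$th power, so $\varphi$ is a ring isomorphism. Taking invariants gives the last assertion.

For uniqueness, let $\tau$ be an automorphism of $\tO_A^\perf$ commuting with $\Pi_A$. It preserves $k_A$, which is the set of $f$ such that $f-b$ is zero or a unit for every $b\in\overline\F_p$. On a cover where $f$ is defined, we have $[\tau(a)\tau(f)-af]=0$ for all $a\in k_A$. By Lemma \ref{indep}, after composing $\tau$ with a power of $\mathrm{Frob}$, it fixes $k_A$, and $\tau f-f$ is always constant. If $\tau f=f+b$ with $f$ nonconstant, then $(f+b)^{p+1}-f^{p+1}$ is also constant, so $b=0$.
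\end{proof}

\begin{theorem}\label{main_affine}
Let $U_A$ and $U_B$ be normal affine varieties of positive dimension over algebraically closed fields of characteristic $p$. Then the natural map
$$\mathrm{Isom}\big(U_A^\perf,U_B^\perf\big)/\mathrm{Frob}^\Z\longrightarrow\mathrm{Isom}\big(\pi_1(U_A),\pi_1(U_B)\big)/\mathrm{Inn}\big(\pi_1(U_B)\big)$$
is bijective. On the left, isomorphisms are taken in the category of schemes.
\end{theorem}

\begin{proof}
The universal cover of $U^\perf$ is $\operatorname{Spec}\tO^\perf$. So an isomorphism of the perfections induces the class of $\Psi$ exactly when it lifts to a $\Psi$--equivariant isomorphism of the rings $\tO^\perf$. Surjectivity and injectivity are therefore the existence and uniqueness statements of Theorem \ref{main_ring}.
\end{proof}

\end{document}
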